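\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\pp}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Igusa's Conjecture for Generic Leading Forms via $U(1)$ Charges of Landau-Ginzburg Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
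This paper concerns Igusa's conjecture on exponential sums, in the form given by Cluckers and Nguyen. For a polynomial of degree $d$ in $n$ variables with nonsingular leading form, it predicts the decay exponent $n/d$. When $d$ divides $2n$, we prove this at all large primes, for every leading form in a dense Zariski open set and for arbitrary lower order terms. For other $(n,d)$ we obtain the exponent $\frac12\lfloor 2n/d\rfloor$. We also give explicit leading forms for which the bound holds, up to $\epsilon$, uniformly in the lower order terms. The proof estimates the $U(1)$ charges of a Landau-Ginzburg model on the jet space, and uses the real structure to turn this estimate into a vanishing theorem. The case of an arbitrary nonsingular leading form remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Complete exponential sums are the local ingredients of the circle method. For $f\in\Z[x_1,\dots,x_n]$ of degree $d\ge2$ and $N\ge1$, they are
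\[
E(f,N)=N^{-n}\sum_{x\in(\Z/N\Z)^n}\exp\bigl(2\pi i f(x)/N\bigr).
\]
One looks for bounds $|E(f,N)|\ll N^{-\sigma+\epsilon}$ with the exponent $\sigma$ as large as possible. Let $f_d$ be the leading form of $f$, and let $s$ be the dimension of its critical locus in $\C^n$.

In one variable, Hua \cite{Hua} obtained the optimal exponent $1/d$. For prime moduli and $s=0$, Deligne \cite{WeilI} obtained $n/2$. For general moduli, Birch's work \cite{Birch} gives $(n-s)/(2^{d-1}(d-1))$. Igusa \cite{Igusa} conjectured that the true exponent is governed by the singularities of $f$. Cluckers and Nguyen \cite{CN} combined his conjecture with the strong monodromy conjecture and with the bounds of Musta\c t\u a and Popa \cite{MP} on minimal exponents. They arrived at the exponent $(n-s)/d$, and proved it for $n\le4$.

Further progress is of three kinds. Cluckers, Musta\c t\u a and Nguyen \cite{CMN} obtained the log canonical threshold as an exponent; this number is at most $1$. There are results for particular classes of singularities, such as Newton nondegenerate ones \cite{CaN} and, recently, isolated weighted homogeneous ones \cite{NY}. Finally, Nguyen \cite{Ng} obtained $(n-s)/(2(d-1))$ at large primes. To our knowledge this is the best exponent in the literature that allows large $n$ and arbitrary lower order terms. These terms are the main difficulty, because they can create very degenerate critical points.

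We approach the problem with an idea that Tang and Yan \cite[\S3.4]{TY} use for the Calabi-Yau/Landau-Ginzburg correspondence. They grade the states of a Landau-Ginzburg (LG) model by $U(1)$ charges, which measure pole order along the associated hypersurface. They show that the real structure reverses the charges, so that a bound on one side yields a bound on the other. We apply this principle to a superpotential on the space of jets. Its singularities are not isolated, so we use mixed Hodge theory in place of harmonic forms. The resulting bound depends only on the leading form, and is semicontinuous in it.

\subsection{Igusa's conjecture}

\begin{conj}[\cite{CN}]\label{conj}
For every $\epsilon>0$ there is $C$ such that $|E(af,N)|\le CN^{-(n-s)/d+\epsilon}$ for all $N\geq 1$ and all $a$ prime to $N$.
\end{conj}

The exponent cannot be improved. Suppose that $f=f_d$ has no nonzero critical point modulo $p$. For $m\ge 2$ only the points $x\equiv0\bmod p$ contribute to $E(f,p^m)$, and therefore
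\begin{equation}\label{sharp}
E(f,p^{jd})=p^{-jn}\qquad(j\ge1).
\end{equation}

\subsection{$U(1)$ charges in LG models}

Let $P$ be a form of degree $d$, possibly zero, in variables $z_1,\dots,z_r$ over a field. Let $\Omega^\bullet$ be the algebra of polynomial differential forms. The state space of the LG model with superpotential $P$ is
\[
H(P)=H^\bullet(\Omega^\bullet,\dd P\wedge).
\]
The scaling action grades it, with $\deg z_i=\deg\dd z_i=1$. A class of degree $D$ has \emph{charge} $D/d$. We write $\gamma(P)$ for the lowest charge of a nonzero class.

For a polynomial $f$ in $n$ variables and $m\ge1$, put $x_i(t)=\sum_{j<m}x_{ij}t^j$ and
\[
W_m(f)=[t^{m-1}]\,f(x_1(t),\dots,x_n(t)),
\]
where $[t^{m-1}]$ extracts a coefficient. This is a polynomial in the $mn$ variables $x_{ij}$.

\begin{defn}
A form $F$ of degree $d$ has \emph{jet charge at least $\sigma$} if $\gamma(W_m(F))\ge m\sigma$ for all $m\ge1$.
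\end{defn}

\subsection{Main theorems}

Our first result says that charges control point counts.

\begin{thm}\label{count}
For every $r$ and $d\ge2$ there are $C$ and $p_0$ with the following property. Let $\F_q$ have characteristic greater than $p_0$, and let $P\in\F_q[z_1,\dots,z_r]$ have degree $d$ and leading form $P_d$. Then
\[
\bigl|\#\{z\in\F_q^r:P(z)=0\}-q^{r-1}\bigr|\le Cq^{\,r-\gamma(P_d)}.
\]
\end{thm}

From now on assume $2n\ge d$, and set
\[
\sigma_{n,d}=\tfrac12\lfloor 2n/d\rfloor .
\]
Thus $\sigma_{n,d}=n/d$ when $d\mid 2n$, and $\sigma_{n,d}>n/d-1/2$ in all cases. With $k=\lfloor n/d\rfloor$, define
\[
M_{n,d}=\sum_{j=0}^{k-1}x_{jd+1}\cdots x_{jd+d}+M'.
\]
Here $M'=0$ if $n-kd<d/2$. Otherwise $M'$ is a monomial of degree $d$ in $\lceil d/2\rceil$ of the remaining variables, with all exponents at most $2$.

\begin{thm}\label{charge}
The following forms have jet charge at least $\sigma_{n,d}$:
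\begin{enumerate}
\item $M_{n,d}$, over any field of characteristic different from $2$;
\item the form of degree $d$ in $n$ variables whose coefficients are independent indeterminates over $\Q$;
\item any integral form of degree $d$ that is congruent to $M_{n,d}$ modulo an odd prime, regarded over $\Q$.
\end{enumerate}
\end{thm}

These two theorems lead to our main result.

\begin{thm}\label{main}
There is a dense Zariski open subset $U$ of the space of forms of degree $d$ in $n$ variables over $\Q$ with the following property. For every $f\in\Z[x_1,\dots,x_n]$ of degree $d$ with $f_d\in U$, there are $C$ and $p_0$ such that
\[
|E(af,p^m)|\le C\,m^{n}p^{-m\sigma_{n,d}}
\]
for all primes $p>p_0$, all $m\ge1$ and all $a$ prime to $p$. The same bound holds for $m\ge2$ whenever $f_d$ is as in Theorem \ref{charge}(3).
\end{thm}

The forms in $U$ are nonsingular. Hence, when $d\mid 2n$, Theorem \ref{main} proves Conjecture \ref{conj} for these polynomials at all large primes, and the exponent is optimal by \eqref{sharp}. At the cost of an $\epsilon$, the bound is also uniform in the lower order terms, as the bounds of Hua and Deligne are.

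\begin{thm}\label{uniform}
Let $\epsilon>0$, and let $F$ be as in Theorem \ref{charge}(3). There is $p_0=p_0(F,\epsilon)$ such that
\[
|E(aF+Q,N)|\le N^{-\sigma_{n,d}+\epsilon}
\]
for every $N$ whose prime factors exceed $p_0$, every $a$ prime to $N$, and every $Q\in\Z[x_1,\dots,x_n]$ of degree less than $d$. The same holds for all integral forms $F$ in a dense Zariski open set $U_\epsilon$.
\end{thm}

For example, if $d\mid n$, then $3(x_1^d+\dots+x_n^d)+M_{n,d}$ is nonsingular, and both theorems apply to it with exponent $n/d$.

\begin{rem}
We do not prove Conjecture \ref{conj} in full. We exclude small primes and a proper closed set of leading forms, and we lose less than $1/2$ in the exponent when $d\nmid 2n$. Our proofs give the exponent $\sigma$ for any leading form of jet charge at least $\sigma$. We do not know whether every nonsingular form has jet charge at least $n/d$. For $F=x^d$, this is a question about the Koszul complexes studied in \cite{GOR}.
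\end{rem}

\begin{rem}
For nonsingular $F$, the critical locus of $W_m(F)$ has codimension $n\lceil m/(d-1)\rceil$. As $m$ grows, estimates that use only this codimension, such as \cite{Hooley}, lead to the exponent $n/(2(d-1))$. The charges carry the additional information that we need. The complex $(\Omega^\bullet,\dd P\wedge)$ of a singular form was used earlier by Dimca \cite[Chapter 6]{Dimca} for hypersurface complements, and by Adolphson and Sperber \cite{AS} for exponential sums over finite fields.
\end{rem}

\subsection{Organization}

In \S\ref{two} we recall the Hodge theory of hypersurface complements. In \S\ref{three} we combine charges with the real structure and prove Theorem \ref{count}. In \S\ref{four} we estimate charges on jet spaces and prove Theorem \ref{charge}. In \S\ref{five} we make the estimates uniform in $m$ and prove Theorems \ref{main} and \ref{uniform}. The appendices contain two standard arguments with resolutions of singularities.

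\section{The Deligne-Dimca theory}\label{two}

Let $G\in\C[z_0,\dots,z_r]$ be a nonzero form of degree $d$, with arbitrary singularities, and put
\[
V_G=\PP^r\setminus\{G=0\}.
\]
Let $\iota$ be contraction with the Euler field $\sum z_i\partial_{z_i}$. A regular $j$-form on $V_G$ can be written as $\omega/G^k$, where $\omega\in\Omega^j$ has degree $kd$ and $\iota\omega=0$. We then say that it has pole order at most $k$.

The group $H^j(V_G,\C)$ carries a mixed Hodge structure. We denote its Hodge filtration by $\mathbf F$ and its Hodge numbers by $h^{u,v}$.

\begin{prop}[\cite{DD,HodgeII}]\label{hodge}
Let $j\ge1$.
\begin{enumerate}
\item For $0\le u\le j$, every class in $\mathbf F^uH^j(V_G,\C)$ is represented by a closed form of pole order at most $j-u+1$.
\item If $h^{u,v}\neq0$, then $0\le u,v\le j$ and $u+v\ge j+1$.
\item Complex conjugation gives $h^{u,v}=h^{v,u}$.
\end{enumerate}
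\end{prop}

\begin{proof}
Deligne and Dimca \cite{DD} show that the Hodge filtration is contained in the pole order filtration. Since $H^i(\PP^r,\Omega^l_{\PP^r}(k))=0$ for $i,k>0$, the latter is computed by global forms. This gives (1); see also \cite[Chapter 6]{Dimca}. Multiple factors of $G$ only weaken the assertion.

The weights of $H^j(V_G)$ are at least $j$, and the part of weight $j$ is the image of $H^j(\PP^r)$ \cite[3.2.15, 3.2.17]{HodgeII}. This image is zero, because $\OO(d)$ is trivial on $V_G$. The remaining assertions are general properties of the cohomology of smooth varieties.
\end{proof}

\section{$U(1)$ Charges, Real Structure and Point Counting}\label{three}

\subsection{Properties of the lowest charge}

The number $\gamma(P)$ is unchanged by field extensions, by linear changes of variables, and by multiplying $P$ by a nonzero scalar. For a form in $r$ variables we have $0\le\gamma(P)\le r/d$, since $\dd z_1\wedge\dots\wedge\dd z_r$ gives a nonzero class. Also $\gamma(0)=0$.

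\begin{lem}\label{basic}
\begin{enumerate}
\item If $P$ and $P'$ are forms of degree $d$ in disjoint sets of variables, then $\gamma(P+P')=\gamma(P)+\gamma(P')$.
\item For each $c$, the condition $\gamma\ge c$ is Zariski open in the space of forms over $\operatorname{Spec}\Z$.
\item $\gamma(G)\ge\gamma(G|_{z_0=0})$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the K\"unneth formula.

The condition in (2) says that the sequences
\[
\Omega^{j-1}_{D-d}\longrightarrow\Omega^j_D\longrightarrow\Omega^{j+1}_{D+d}\qquad(D<cd)
\]
are exact, where subscripts denote degrees. These are finitely many complexes of finite free modules. Exactness at a point is a lower bound for the sum of two ranks, so it is an open condition.

For (3), extend the field so that it is infinite, and consider $G(\lambda z_0,z_1,\dots,z_r)$. For $\lambda\ne0$ its lowest charge is $\gamma(G)$. For $\lambda=0$ it is $\gamma(G|_{z_0=0})$, by (1). Now apply (2).
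\end{proof}

\subsection{Charges and the real structure}

The next lemma is Griffiths' reduction of pole order \cite{Griffiths}.

\begin{lem}\label{pole}
Let $G$ be as in \S\ref{two}, let $j\geq1$, and let $1\le k<\gamma(G)$. Every closed $j$-form on $V_G$ of pole order at most $k$ is exact.
\end{lem}

\begin{proof}
Let $\omega/G^k$ be closed, so that $G\,\dd\omega=k\,\dd G\wedge\omega$. Then $\dd G\wedge\dd\omega=0$. The charge of $\dd\omega$ is $k<\gamma(G)$. Hence $\dd\omega=\dd G\wedge\eta$ for some $\eta\in\Omega^j$ of degree $(k-1)d$. By Cartan's formula,
\[
kd\cdot\omega=\iota\,\dd\omega=d\cdot G\eta-\dd G\wedge\iota\eta .
\]
If $k=1$, then $\eta=0$, because a nonzero $j$-form has positive degree. So $\omega=0$. If $k>1$, then $\iota\eta/G^{k-1}$ is a form on $V_G$, and
\[
\frac{\omega}{G^k}-\frac1{k(k-1)d}\,\dd\Bigl(\frac{\iota\eta}{G^{k-1}}\Bigr)
=\frac1{G^{k-1}}\Bigl(\frac\eta k-\frac{\dd\iota\eta}{k(k-1)d}\Bigr).
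\]
The right side is closed and has pole order at most $k-1$. We conclude by induction on $k$.
\end{proof}

This lemma restricts one of the two Hodge indices. The real structure then restricts the other.

\begin{prop}\label{vanish}
If $j\ge1$ and $H^j(V_G,\C)\ne0$, then $j\ge2\gamma(G)-1$.
\end{prop}

\begin{proof}
Choose $(u,v)$ with $h^{u,v}\ne0$. Then $\mathbf F^uH^j\neq0$, so Proposition \ref{hodge}(1) and Lemma \ref{pole} give $j-u+1\ge\gamma(G)$. By Proposition \ref{hodge}(3), also $j-v+1\ge\gamma(G)$. Adding these inequalities and using Proposition \ref{hodge}(2), we get
\[
2\gamma(G)\le 2j+2-(u+v)\le j+1.\qedhere
\]
\end{proof}

\subsection{Point counting}

\begin{proof}[Proof of Theorem \ref{count}]
We first show that, in large characteristic, every nonzero form $G$ of degree $d$ in $r+1$ variables satisfies
\begin{equation}\label{VG}
\#V_G(\F_q)=q^r+O_{r,d}\bigl(q^{\,r-\gamma(G)}\bigr).
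\end{equation}
Fix one of the finitely many possible values $c$ of $\gamma$. By Lemma \ref{basic}(2), the nonzero forms with $\gamma\ge c$ make up a scheme $S$ of finite type over $\Z[1/2]$. The geometric \'etale cohomology groups $H^i_c(V_G,\Q_2)$ are the stalks of constructible sheaves on $S$. In particular, their dimensions are bounded.

By Proposition \ref{vanish}, Poincar\'e duality and the comparison theorem, the stalks with
\[
2r-2c+1<i<2r
\]
vanish at all points of characteristic zero. By constructibility they vanish in all sufficiently large characteristics.

Let $Y=\{G=0\}\subset\PP^r$. For $i<2r$ the restriction $H^i(\PP^r)\to H^i(Y)$ is injective, so $H^i_c(V_G)$ is a quotient of $H^{i-1}(Y)$. By \cite[3.3.4]{WeilII}, its Frobenius eigenvalues have modulus at most $q^{(i-1)/2}$. When the group is nonzero, this is at most $q^{r-c}$. The group $H_c^{2r}$ contributes $q^r$. The trace formula now gives \eqref{VG}.

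Finally, let $G$ be the homogenization of $P$. Lemma \ref{basic}(3) gives $\gamma(G)\ge\gamma(P_d)$. Since $\{P\ne0\}=V_G\setminus V_{P_d}$, two applications of \eqref{VG} give
\[
\#\{P\ne0\}=q^r-q^{r-1}+O_{r,d}\bigl(q^{\,r-\gamma(P_d)}\bigr).\qedhere
\]
\end{proof}

\section{Landau-Ginzburg Models on Jet Spaces}\label{four}

\subsection{Loop rotation}

Besides scaling, the jet space has a second action, which rotates $t$.

\begin{lem}\label{loop}
Let $F$ be a form of degree $d$, and let $a(t)$ be a polynomial with $a(0)\neq0$. Then
\[
\gamma\bigl([t^{m-1}]\,a(t)F(x(t))\bigr)\ge\gamma(W_m(F)).
\]
\end{lem}

\begin{proof}
We may assume that the field is infinite. Put $P_\lambda=[t^{m-1}]\,a(\lambda t)F(x(t))$. The substitution $x(t)\mapsto x(\lambda t)$ turns $P_\lambda$ into $\lambda^{m-1}P_1$. Hence $\gamma(P_\lambda)=\gamma(P_1)$ for $\lambda\ne0$. Since $P_0=a(0)W_m(F)$, the claim follows from Lemma \ref{basic}(2).
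\end{proof}

\subsection{Charges of monomials}

If $F$ is a monomial, each variable can be scaled separately, and $H(W_m(F))$ has one charge for each variable. We bound these charges one at a time, using a standard fact about depth.

\begin{lem}\label{depth}
Let $K^\bullet$ be a bounded complex of finite free modules over a regular ring $R$. Let $j$ be the least index with $H^j(K^\bullet)\ne0$. Let $\pp$ be an associated prime of $H^j(K^\bullet)$, with height $h$ and residue field $\kappa$. Then $H^{j-h}(K^\bullet\otimes_R\kappa)\ne0$.
\end{lem}

\begin{proof}
Localize at $\pp$. By the minimality of $j$, the group $H^j(R\Hom(\kappa,K^\bullet))$ equals $\Hom(\kappa,H^j(K^\bullet))$, which is nonzero. On the other hand,
\[
R\Hom(\kappa,K^\bullet)\cong R\Hom(\kappa,R)\otimes_R K^\bullet\cong(\kappa\otimes_R K^\bullet)[-h].\qedhere
\]
\end{proof}

\begin{prop}\label{monomial}
Let $M=x_1^{e_1}\cdots x_r^{e_r}$ have degree $d\ge2$, with all $e_i\in\{1,2\}$, and put $e=\max e_i$. Over a field of characteristic different from $2$, the form $M$ has jet charge at least $1/e$.
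\end{prop}

\begin{proof}
Let $W=W_m(M)$. Let $D_i$ denote the degree in the coefficients of $x_i(t)$ and their differentials. The operator $\dd W\wedge$ raises $D_i$ by $e_i$, so $H(W)$ is graded by $(D_1,\dots,D_r)$. We claim that every nonzero multihomogeneous class satisfies
\begin{equation}\label{Di}
D_i\ge me_i/e\qquad(1\le i\le r).
\end{equation}
Summing over $i$ then gives total degree at least $md/e$, as required.

By symmetry it suffices to take $i=1$. Write $z(t)=x_1(t)$ and $y(t)=\prod_{i>1}x_i(t)^{e_i}$, so that
\[
W=[t^{m-1}]\,y(t)z(t)^{e_1}.
\]
Let $R$ be the polynomial ring in the coefficients of $x_2(t),\dots,x_r(t)$. For $b\in\Z$, let $K_b^j$ be the space of $j$-forms with $D_1=b+e_1j$. Each $K_b^\bullet$ is a bounded complex of finite free $R$-modules, and $(\Omega^\bullet,\dd W\wedge)$ is their direct sum.

Fix $b$ such that $K_b^\bullet$ is not exact, and let $j$ be the least index with $H^j(K^\bullet_b)\ne0$. It is enough to prove \eqref{Di} for $D_1=b+e_1j$. Take $\pp$, $h$ and $\kappa$ as in Lemma \ref{depth}. Then $K_b^\bullet\otimes\kappa$ has nonzero cohomology in $z$-degree $D_1-e_1h$.

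Filter this fiber by the number of factors $\dd x_{il}$ with $i>1$. The associated graded complex is the tensor product of an exterior algebra with the complex $(\Omega_z^\bullet,\dd W_\pp\wedge)$. Here $W_\pp\in\kappa[z_0,\dots,z_{m-1}]$ is the specialization of $W$. Therefore
\begin{equation}\label{fiber}
(\Omega_z^\bullet,\dd W_\pp\wedge)\text{ has nonzero cohomology in $z$-degree }D_1-e_1h .
\end{equation}

Let $v_i$ and $v$ be the orders of $x_i(t)$ and $y(t)$ in $\kappa[t]/(t^m)$, where zero is given order $m$. The prime $\pp$ contains the first $v_i$ coefficients of $x_i(t)$ for each $i>1$. Also $v\le\sum_{i>1}e_iv_i$. Hence
\begin{equation}\label{height}
h\ge\sum_{i>1}v_i\ge v/e .
\end{equation}
There are two cases.
\begin{itemize}
\item If $e_1=1$, then $W_\pp$ is a linear form, and it is nonzero unless $v=m$. Wedging with a nonzero constant $1$-form is exact. So \eqref{fiber} forces $v=m$ and $D_1-h\ge0$. By \eqref{height}, $D_1\ge m/e$.
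\item If $e_1=2$, then $e=2$, and $W_\pp$ is a quadratic form of rank $m-v$. Diagonalizing it and using the K\"unneth formula, we see that its cohomology lies in $z$-degrees at least $m-v$. By \eqref{fiber} and \eqref{height}, $D_1\ge m-v+2h\ge m$.
\end{itemize}
This proves \eqref{Di}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charge}]
The monomials of $M_{n,d}$ involve disjoint sets of variables. By Proposition \ref{monomial}, each of the first $k$ has jet charge at least $1$, and $M'$ has jet charge at least $1/2$ when it is present. Lemma \ref{basic}(1) gives (1).

For each $m$, the condition $\gamma(W_m(F))\ge m\sigma_{n,d}$ defines an open subset of the space of forms $F$ over $\operatorname{Spec}\Z$. Open sets are stable under generization. The forms in (2) and (3) specialize to forms in (1), so they satisfy this condition for every $m$.
\end{proof}

\section{Igusa's Conjecture for Generic Leading Forms}\label{five}

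\subsection{Mean values of exponential sums}

Let $\OO$ be $\Z_p$ or $\F_q[[t]]$, with uniformizer $\pi$ and residue field $\F_q$. Let $g,g_1,\dots,g_L$ be polynomials over $\OO$ in $n'$ variables, with $\deg g\le d$ and $\deg g_l<d$. We allow $L=0$. Let $\mu(m,m')$ be the Haar measure of
\[
\{x\in\OO^{n'}:\ \ord g_l(x)\ge m\text{ for all }l,\ \ \ord g(x)\ge m'\},
\]
and put $\delta_m=\mu(m,m)-q^{-1}\mu(m,m-1)$.

Let $\psi_m$ be a primitive additive character of $\OO/\pi^m$. Orthogonality of characters gives
\begin{equation}\label{mean}
\delta_m=(1-q^{-1})\avg_{a,b}\int_{\OO^{n'}}\psi_m\Bigl(ag+\sum_lb_lg_l\Bigr)\dd x ,
\end{equation}
where the average is over $a\in(\OO/\pi^m)^\times$ and $b\in(\OO/\pi^m)^L$.

\begin{lem}\label{fixedm}Let $\OO=\F_q[[t]]$, and let $g$ and the $g_l$ have coefficients in $\F_q$. Suppose that the degree $d$ part $F$ of $g$ satisfies $\gamma(W_m(F))\ge m\sigma>0$. If the characteristic exceeds $p_m$, then
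\[
|\delta_m|\le C_mq^{-m\sigma}.
\]
Here $p_m$ and $C_m$ depend only on $m$, $n'$ and $d$.
\end{lem}

\begin{proof}
Take $\psi_m=\psi\circ[t^{m-1}]$, where $\psi$ is a nontrivial character of $\F_q$. Put
\[
P_{a,b}=[t^{m-1}]\Bigl(a(t)g(x(t))+\sum_lb_l(t)g_l(x(t))\Bigr).
\]
Averaging \eqref{mean} over the multiples of $(a,b)$ by $\F_q^\times$, we obtain
\[
\delta_m=\avg_{a,b}\bigl(q^{-mn'}\#\{P_{a,b}=0\}-q^{-1}\bigr).
\]
By Lemma \ref{loop}, the degree $d$ part of $P_{a,b}$ has lowest charge at least $m\sigma$. In particular it is nonzero. Now apply Theorem \ref{count}.
\end{proof}

\subsection{Uniformity in $m$}

In Lemma \ref{fixedm}, both the constant and the excluded primes depend on $m$. In a family of polynomials, so does the open set on which the hypothesis holds. The next proposition removes all three dependences.

\begin{prop}\label{allm}
Let $T$ be an integral affine $\Q$-variety. Let $g,g_1,\dots,g_L$ be nonzero polynomials in $n'$ variables over $\Q[T]$, with $\deg g=d$ and $\deg g_l<d$. Suppose that the leading form of $g$ has jet charge at least $\sigma>0$ over $\Q(T)$.

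Then there are a constant $C$ and a model $\T$, of finite type over $\Z$, of a dense open subset of $T$, such that
\[
|\delta_m|\le C\,m^{n'}q^{-m\sigma}
\]
for all $m\ge1$, all $\OO$ as above, and all points of $\T(\OO)$.
\end{prop}

\begin{proof}
Take $\T$ and the sheaves $\mathcal F_i$ from Lemma \ref{denef}. They do not depend on $m$. At a point of $\T(\OO)$ with reduction $\tau\in\T(\F_q)$, that lemma gives
\begin{equation}\label{expand}
B(q)\,\delta_m=\sum_{i,j}c_{ij}(m)\,q^{-j}\Tr(\Frob_\tau,\mathcal F_i),\qquad
\sum_{i,j}|c_{ij}(m)|\le Cm^{n'}.
\end{equation}
Here $\mathcal F_i$ is lisse and pure of weight $w_i$, and $B(q)$ lies between two positive constants. Consider the virtual lisse sheaf formed by the terms of excessive weight:
\[
\mathcal V_m=\sum_{w_i-2j>-2m\sigma}c_{ij}(m)\,[\mathcal F_i(j)].
\]
The remaining terms of \eqref{expand} contribute $O(m^{n'}q^{-m\sigma})$. So it suffices to show that the character of $\mathcal V_m$ is zero for every $m$.

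Fix $m$. By Lemma \ref{basic}(2), there is a dense open subscheme $\T_m\subset\T$ on which the hypotheses of Lemma \ref{fixedm} hold, including the one on the characteristic. Let $\tau$ be a closed point of $\T_m$ with residue field $\F_q$. For each $k\ge1$, apply Lemma \ref{fixedm} to $\tau$, viewed as a constant point over $\F_{q^k}[[t]]$. Together with \eqref{expand}, this gives
\[
\Tr(\Frob_\tau^k,\mathcal V_m)=O_m(q^{-km\sigma}).
\]
The left side is a finite sum $\sum_\alpha n_\alpha\alpha^k$ over distinct numbers $\alpha$ with $|\alpha|>q^{-m\sigma}$. The bound shows that $\sum_\alpha n_\alpha/(1-\alpha u)$ has no pole in the disc $|u|<q^{m\sigma}$. Hence every $n_\alpha$ is zero.

Thus the character of $\mathcal V_m$ vanishes on the Frobenius classes of the closed points of $\T_m$. Since $\T$ is normal and integral, these classes are dense in $\pi_1(\T)$ by the Chebotarev theorem \cite[Chapter 9]{Serre}. The character is continuous, so it is zero.
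\end{proof}

A rational point of $\T_\Q$ lies in $\T(\Z_p)$ for all large $p$. Proposition \ref{allm} therefore applies to it at all large primes.

\subsection{Proofs of the main theorems}

For a fixed polynomial, the mean square controls each individual sum. The following consequence of resolution of singularities is essentially contained in \cite{Report}. We prove it in Appendix \ref{appB}.

\begin{prop}\label{single}
Let $f\in\Z[x_1,\dots,x_n]$ be nonconstant. There are $C$ and $p_0$ such that, for all $p>p_0$ and $m\ge2$,
\[
\max_a|E(af,p^m)|^2\le C\avg_a|E(af,p^m)|^2,
\]
where $a$ runs over $(\Z/p^m\Z)^\times$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\sigma=\sigma_{n,d}$. Let $T$ be an integral closed $\Q$-subvariety of the space of polynomials of degree at most $d$. Suppose that the degree $d$ part of its generic point $f$ has jet charge at least $\sigma$. Take $L=0$ and
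\[
g(x,y)=f(x)-f(y).
\]
By Lemma \ref{basic}(1), the leading form of $g$ has jet charge at least $2\sigma$. Proposition \ref{allm} and \eqref{mean} show that, for every $f\in\Z[x]$ in a dense open subset of $T$ and all large $p$,
\[
\avg_a|E(af,p^m)|^2\le Cm^{2n}p^{-2m\sigma}.
\]
By Proposition \ref{single}, such an $f$ satisfies the required bound for $m\ge2$. Taking $T$ to be a point and using Theorem \ref{charge}(3), we obtain the last assertion of the theorem.

To construct $U$, we use Noetherian induction, starting with $T$ equal to the whole space of polynomials.
\begin{itemize}
\item Suppose that $T$ dominates the space of forms under $f\mapsto f_d$. By Theorem \ref{charge}(2), the previous paragraph applies to $T$. We continue with the irreducible components of the complement of the resulting open subset.
\item Otherwise, we record the closure of the image of $T$ and stop.
\end{itemize}
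The process ends after recording finitely many proper closed sets of forms. Let $U$ be the complement of these sets and of the discriminant hypersurface. Every $f$ with $f_d\in U$ lies in one of the open subsets produced in the first case. This proves the bound for $m\ge2$.

For $m=1$ and large $p$, Deligne's theorem \cite[8.4]{WeilI} gives $|E(af,p)|\le(d-1)^np^{-n/2}$. This suffices, since $\sigma\le n/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
We use the classical device of high moments. Write $\sigma=\sigma_{n,d}$, and let $\phi_1,\dots,\phi_L$ be the nonconstant monomials of degree less than $d$. Choose $k$ with $(L+1)/(2k)\le\epsilon/2$. In $n'=2kn$ variables, put
\[
g=\sum_{i=1}^k\bigl(F(x^{(i)})-F(y^{(i)})\bigr),\qquad
g_l=\sum_{i=1}^k\bigl(\phi_l(x^{(i)})-\phi_l(y^{(i)})\bigr).
\]
For the first assertion, let $T$ be the point $F$. For the second, let $T$ be the space of all forms. In both cases $g$ has jet charge at least $2k\sigma$ over $\Q(T)$, by Theorem \ref{charge} and Lemma \ref{basic}(1). Apply Proposition \ref{allm}, and in the second case put $U_\epsilon=\T_\Q$. By \eqref{mean}, for all large $p$ and all $m\ge1$,
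\[
\avg_{a,b}\Bigl|E\Bigl(aF+\sum_lb_l\phi_l,\,p^m\Bigr)\Bigr|^{2k}\le Cm^{2kn}p^{-2km\sigma}.
\]
The average has at most $p^{m(L+1)}$ terms, and the constant term of $Q$ does not affect $|E(aF+Q,p^m)|$. Hence
\[
|E(aF+Q,p^m)|\le C^{1/(2k)}m^np^{-m\sigma+m\epsilon/2}\le p^{-m(\sigma-\epsilon)}
\]
for all $a$, $Q$ and $m$, once $p$ is large enough.

For general $N$, the Chinese remainder theorem writes $E(aF+Q,N)$ as a product of sums of the same shape, one for each prime power exactly dividing $N$. The theorem follows.
\end{proof}

\appendix

\section{Denef's Formula}

We record Denef's formula \cite{Denef} in the form used in \S\ref{five}.

\begin{lem}\label{denef}
Let $T$, $g$ and $g_l$ be as in Proposition \ref{allm}. There are
\begin{itemize}
\item a normal integral model $\T$, of finite type over $\Z[1/2]$, of a dense open subset of $T$;
\item finitely many pure lisse $\Q_2$-sheaves $\mathcal F_i$ on $\T$, with algebraic Frobenius eigenvalues;
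\item a finite product $B(q)=\prod(1-q^{-\nu_i})$ with integers $\nu_i\ge1$;
\item integers $c_{ij}(m)$,
\end{itemize}
such that \eqref{expand} holds for all $m$, all $\OO$ and all points of $\T(\OO)$.
\end{lem}

\begin{proof}
Over $\Q(T)$, choose a projective log resolution $Y\to\mathbb A^{n'}$ of $g$ and, if $L>0$, of the ideal $(g_1,\dots,g_L)$. Write the divisors of $g$, of this ideal, and of the Jacobian as
\[
\sum N_iE_i,\qquad\sum N_i'E_i,\qquad\sum(\nu_i-1)E_i .
\]
Let $E_I^\circ$ be the set of points that lie on $E_i$ exactly for $i\in I$. It is empty if $|I|>n'$. Choose also a smooth projective compactification of $Y$ in which the boundary and the closures of the $E_i$ have simple normal crossings. Spread these data out over a normal integral scheme $\T$. After shrinking $\T$, they have the same properties in every fiber.

Fix a point of $\T(\OO)$ with reduction $\tau$. The map $Y(\OO)\to\OO^{n'}$ is bijective outside sets of measure zero. Consider the points of $Y(\OO)$ that meet $E_i$ to order $k_i\ge1$ for $i\in I$ and miss the other $E_i$. By change of variables on each residue disc, their image has measure
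\[
q^{-n'}\,\#E_{I,\tau}^\circ(\F_q)\prod_{i\in I}(q-1)q^{-k_i\nu_i}.
\]
On this image, $\ord g=\sum k_iN_i$ and $\min_l\ord g_l=\sum k_iN_i'$.

The conditions defining $\mu(m,m)$ and $\mu(m,m-1)$ therefore depend only on $I$ and the numbers $\min(k_i,m)$. There are $O(m^{n'})$ possibilities for these data. Summing over $k_i\ge m$ replaces $q^{-k_i\nu_i}$ by $q^{-m\nu_i}/(1-q^{-\nu_i})$. It follows that $B(q)\delta_m$ is a sum of $O(m^{n'})$ terms
\[
\pm\, q^{-j}\,\#E^\circ_{I,\tau}(\F_q),
\]
and that the list of these terms depends only on $m$.

By inclusion and exclusion, each $\#E^\circ_{I,\tau}(\F_q)$ is a fixed integral combination of point counts of fibers of smooth projective $\T$-schemes. Take the $\mathcal F_i$ to be the relative cohomology sheaves of these schemes. They are lisse, and they are pure by \cite[1.6]{WeilI}. The trace formula gives \eqref{expand}.
\end{proof}

\section{Proof of Proposition \ref{single}}\label{appB}

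Let $R\in\Q[u]$ be the monic squarefree polynomial whose roots are the critical values of $f$. Choose a log resolution $Y\to\mathbb A^n$ of $R\circ f$ over $\Q$, and let $A$ be the product of its nonzero multiplicities $N_i$. For large $p$, the following statements hold:
\begin{itemize}
\item $R$ is $p$-integral and separable modulo $p$;
\item every critical point of $f$ modulo $p$ is a zero of $R\circ f$, by the Nullstellensatz;
\item the resolution has good reduction, and $p\nmid A$.
\end{itemize}

Let $m\ge2$. A residue class modulo $p$ on which $\nabla f\not\equiv0$ contributes nothing to $E(af,p^m)$. By Hensel's lemma,
\[
E(af,p^m)=\sum_{z}\exp(2\pi iaz/p^m)\,I_z(a),
\]
where $z$ runs over the roots of $R$ in $\Z_p$, and
\[
I_z(a)=\int_{f\equiv z\bmod p}\exp\bigl(2\pi ia(f-z)/p^m\bigr)\,\dd x .
\]

Consider a residue disc of $Y(\Z_p)$ lying over $\{f\equiv z\}$. It has coordinates $y\in(p\Z_p)^n$ in which $f-z$ is a unit times $\prod y_i^{N_i}$, with $N_1>0$, and in which the measure is $\prod|y_i|^{\nu_i-1}\dd y$. Since $p\nmid N_1$, we can make the unit constant by changing $y_1$. Rescaling $y_1$ by units then shows that $I_z(a)$ is unchanged when $a$ is multiplied by the $A$-th power of a unit. So $I_z$ is a linear combination of the characters $\chi$ of $\F_p^\times$ with $\chi^A=1$.

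Thus $a\mapsto E(af,p^m)$ is a linear combination of at most $A\deg R$ functions
\[
a\longmapsto\chi(a)\exp(2\pi iaz/p^m).
\]
These functions have modulus $1$. They are pairwise orthogonal on $(\Z/p^m\Z)^\times$, because $m\ge2$ and the roots $z$ are distinct modulo $p$. The Cauchy-Schwarz inequality gives the proposition with $C=A\deg R$. \qed

\end{document}
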